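\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\CC{\mathbb C}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}
\def\cX{\mathcal X}\def\cM{\mathcal M}\def\cR{\mathcal R}\def\cE{\mathcal E}
\def\la{\lambda}\def\ep{\epsilon}\def\Ga{\Gamma}\def\La{\Lambda}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{A Dehn Surgery Formula for the $SU(3)$ Casson Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $SU(3)$ Casson invariant of $1/k$ surgery on an arbitrary knot in a homology sphere is shown to be a quadratic polynomial in $k$ plus the integral of a Bernoulli function over the $SU(2)$ character curve of the knot. The leading coefficient is $6c_4+3c_2^2+\frac23c_2$, where the $c_i$ are the coefficients of the Conway polynomial. The integer valued invariant of Boden, Herald and Kirk is shown to differ by a bounded amount from a quadratic polynomial with leading coefficient $6c_4+3c_2^2$. Both invariants are computed for all $1/k$ surgeries on the figure eight knot.
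\end{abstract}
\maketitle

\section{Introduction}

This article determines how the $SU(3)$ Casson invariant changes under Dehn surgery on an arbitrary knot. Throughout, $K$ is a knot in an integral homology sphere $X$, its Conway polynomial is $1+c_2z^2+c_4z^4+\cdots$, and $X_k$ is the result of $1/k$ surgery on $K$. Casson's invariant satisfies $\la_{SU(2)}(X_k)=\la_{SU(2)}(X)+kc_2$. When Boden and Herald defined $\la_{SU(3)}$ in \cite{BH}, they asked whether it obeys any surgery relation.

The evidence so far has come from examples. Boden, Herald, Kirk and Klassen \cite{BHKK} proved surgery formulas for the spectral flow, Chern--Simons and rho invariants that enter the correction term. From these they computed $\la_{SU(3)}(X_k)$ for the $(2,q)$ torus knots with $q\le9$, and found rational functions of $k$. They asked whether any of the coefficients come from knot polynomials, and suggested the figure eight knot as a further case. Boden, Herald and Kirk then introduced an integer valued variant $\tau_{SU(3)}$ \cite{BHK1} and computed it for Brieskorn spheres \cite{BHK2}. On the torus knots they examined it grows like $(6c_4+3c_2^2)k^2$, and they proposed this growth rate for all knots. There are related computations in \cite{BHi,CLM}. Even quadratic growth is recorded only as an expectation in Bai's article \cite{Bai}.

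To state our results, conjugate an $SU(2)$ representation of the knot group so that the meridian and longitude go to $e^{2\pi im}$ and $e^{2\pi in}$. The irreducible representations sweep out a curve in the $(m,n)$ torus, and this curve carries a natural 1--cycle $C$ (Subsection \ref{cycle}). Let
$$B_1(u)=\{u\}-\tfrac12,\qquad B_2(u)=\{u\}^2-\{u\}+\tfrac16$$
be the periodic Bernoulli functions. The main result (Theorem \ref{main}) is that for every knot there is a number $b(K)$ such that, for all $k\in\ZZ$,
\begin{equation}\label{formula}
\begin{split}
\la_{SU(3)}(X_k)=\la_{SU(3)}(X)&+\bigl(6c_4+3c_2^2+\tfrac23c_2\bigr)k^2+b(K)\,k\\
&+\int_C\bigl(B_2(m+kn)-B_2(m)\bigr)\,dn .
\end{split}
\end{equation}
There is no regularity hypothesis on any representation variety. We deduce (Theorem \ref{tauthm}) that for every knot
$$\tau_{SU(3)}(X_k)=(6c_4+3c_2^2)k^2+b'(K)\,k+O(1).$$
The bounded term is really present. For the figure eight knot, whose surgeries with $|k|\ge2$ are hyperbolic, $\tau_{SU(3)}(X_k)$ is $3k^2$ for even $k$ and $3k^2+1$ for odd $k$ (Theorem \ref{eight}). We do not express $b(K)$ or $b'(K)$ through classical invariants. The value of $\la_{SU(3)}$ on $X$ and on one other surgery determines $b(K)$, and $b(K)=0$ for amphichiral knots in $S^3$.

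As in Casson's work \cite{AM}, we realize surgery by a Dehn twist along a separating curve on a Heegaard surface. Bai's theorem \cite{Bai} expresses $\la_{SU(3)}$ as an equivariant Lagrangian intersection number. We extend this number to a family of twists built from Goldman's flows \cite{Go} and compute its variation, which produces the integral in (\ref{formula}). The key observation is that the Dehn twist can be deformed, in two ways, to maps that are the identity on large sets. Together these sets miss only the representations whose longitude is near one central element. The second difference in $k$ therefore localizes there, and becomes the knot invariant studied by Frohman \cite{Fr} and Boden--Nicas \cite{BN}. Three universal constants remain, and we read them off from the computations for $K(2,3)$ and $K(2,5)$ in \cite{BHKK}. One sign in \cite{BHKK} has to be changed for this purpose; see Remark \ref{sign}.

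\section{Preliminaries}

\subsection{The two invariants}
We use the $(-\varepsilon,-\varepsilon)$ convention for spectral flow. Let $SF(A)$ be the $su(3)$ spectral flow of the odd signature operator from the trivial connection to $A$. For reducible $A$, let $SF_{\CC^2}(A)$ be the part normal to the reducible stratum, counted over $\CC$, and put $\ep(A)=-(-1)^{SF(A)}$. For a small generic perturbation,
\begin{equation}\label{def}
\la_{SU(3)}(X)=\sum_{A\ \rm irreducible}(-1)^{SF(A)}+\sum_{A\ \rm reducible}\ep(A)\bigl(SF_{\CC^2}(A)-2cs(\hat A)+1\bigr).
\end{equation}
The sums run over nontrivial perturbed flat gauge orbits, and $\hat A$ is a reducible flat connection near $A$ \cite{BH}. If $c$ is a component of the irreducible $SU(2)$ character variety, let $\chi(c)$ be the sum of the signs $\ep(A)$ near $c$. By Taubes' theorem \cite{Ta}, $\sum_c\chi(c)=2\la_{SU(2)}(X)$.

\begin{remark}\label{sign}
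The reducible sum in (\ref{def}) has the sign found in Theorem 1 of the arXiv version of \cite{BH}, and in \cite{Bai}. The opposite sign is printed in \cite[Definition 5.9]{BHKK} and repeated in \cite{BHK1}. With the $(-\varepsilon,-\varepsilon)$ convention, only (\ref{def}) is independent of the perturbation. To see this, consider the model $\frac14|z|^4-\frac t2|z|^2$ on $\CC$. When $t$ becomes positive, $SF_{\CC^2}$ at the origin drops by one. At the same time an irreducible orbit is born, and its spectral flow has parity opposite to that of the origin. Thus, in the notation of \cite[Table 3]{BHKK}, the invariant is $\la'_{SU(3)}-\la''_{SU(3)}$. The entries of that table are unaffected.
\end{remark}

For a nontrivial $SU(2)$ representation $\alpha$, put $h^1(\alpha)=\dim_\CC H^1(X;\CC^2_\alpha)$. Its rho invariant is $\varrho=2SF_{\CC^2}-4cs+2-h^1$. By \cite[proof of Lemma 6]{BHK1}, with the sign of (\ref{def}), the integer valued invariant is
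\begin{equation}\label{taudef}
\tau_{SU(3)}=\la_{SU(3)}-\tfrac12\sum_c\chi(c)\,\bar\varrho(c),\qquad
\bar\varrho(c)=\tfrac12\Bigl(\max_c(\varrho+h^1)+\min_c(\varrho-h^1)\Bigr).
\end{equation}
Both invariants are unchanged by reversal of orientation.

\subsection{Twisted Heegaard splittings}
Let $G=SU(3)$, $\bar G=G/\ZZ_3$ and $H=\{\diag(t,t,t^{-2})\}$. We write $e^{2\pi in}$ for $\diag(e^{2\pi in},e^{-2\pi in},1)$, and a dot for conjugation.

Choose a Seifert surface $F$ of genus $g\ge2$ such that the complement $W$ of $F\times[-1,1]$ is a handlebody \cite{AM}. Let $V$ be its Seifert matrix. The Heegaard surface $\Sigma$ is the union of two copies of $F$ along $K$. A constant is called \emph{universal} if it depends only on $g$.

Let $R=\Hom(\pi_1F,G)=G^{2g}$, and let $\Phi\colon R\to G$ be evaluation on $\partial F$. The set $M$ of pairs $(x,y)\in R\times R$ with $\Phi(x)\Phi(y)^{-1}$ in a small ball about $1$ is Jeffrey's extended moduli space \cite{Je}. It is a Hamiltonian $G$--manifold with symplectic form $\omega$ and zero level $M_0=\Hom(\pi_1\Sigma,G)$. Put $\ell(x,y)=\Phi(x)$, and let $\theta$ be the trivial representation. The handlebodies $W$ and $F\times[-1,1]$ give invariant Lagrangians $L\cong G^{2g}$ and $D=\{(y,y)\}$ in $M_0$.

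Let $Z$ be the knot exterior, with meridian $\mu$ and longitude $\la$. We label the sides of $F$ so that a representation $\alpha$ of $\pi_1Z$ is a point $(x,y)\in L$ together with a matrix $\alpha(\mu)$ such that $\alpha(\mu)\cdot x=y$. Then $\alpha(\la)=\ell$, and $\alpha$ extends over $X_k$ exactly when $\alpha(\mu)=\ell^{-k}$.

We call a set or map \emph{definable} if it is definable in the o-minimal structure $\RR_{\rm an,exp}$ \cite{DM}. Definable sets have finitely many components and are locally connected by piecewise $C^1$ arcs. A definable family over an interval is trivial away from finitely many parameters, and bounded definable curves are piecewise $C^1$ and have limits. A \emph{test function} is a smooth definable class function $f$ on $G$ with $f(1)=0$. Smooth definable cutoff functions exist in this structure.

Scale the invariant metric on $su(3)$ so that $2\pi i\diag(1,-1,0)$ has length one. For $k\in\ZZ$ and a test function $f$, define the \emph{twist}
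$$\phi_{k,f}(x,y)=\bigl(T_{k,f}(\ell)\cdot x,\,y\bigr),\qquad T_{k,f}(\ell)=\ell^k\exp\nabla f(\ell).$$
Twists preserve $\ell$, and $\phi_{k,f}\phi_{k',f'}=\phi_{k+k',f+f'}$. The map $\phi_{k,0}$ is induced by a power of the Dehn twist along $K$, and $(L,\phi_{k,0}D)$ comes from a Heegaard splitting of $X_k$. After rescaling $\omega$, the maps $\phi_{0,tf}$ form the Hamiltonian flow of $f\circ\ell$ \cite{Go,AMM}. So all twists are equivariant symplectomorphisms. Write $f(n)=f(e^{2\pi in})$. At a point of the fixed set $M^H$ with $\ell=e^{2\pi in}$, the twist conjugates $x$ by $e^{2\pi i(kn+f'(n))}$.

A twist fixes all abelian representations, and its derivative at $\theta$ is the identity. Let $L'=\phi_{k,f}D$. Since $X$ is a homology sphere, $\theta$ is a transverse point of $L\cap L'$ and is its only abelian point. Every other point is either irreducible or conjugate to an irreducible $SU(2)$ representation, with stabilizer $H$. Points with stabilizer conjugate to $H$ are called \emph{reducible}.

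\subsection{The symplectic formula}
The invariant Lagrangians near $L$ are the graphs $L_h$ of $dh$ in a Weinstein neighborhood, where $h$ is a small invariant function on $L$. Call $h$ \emph{nondegenerate} if $L_h$ meets $L'$ cleanly along each orbit of intersection. Such $h$ form an open dense set, by Wasserman's theorem \cite{Wa} applied in the charts described below.

A \emph{capping} of a reducible point $p\in L_h^H\cap L'^H$ is a bigon $v$ in $M^H$ with corners $\theta$ and $p$ and with sides in $L_h^H$ and $L'^H$. Cappings exist and are unique up to homotopy and the addition of spheres. Indeed, the determinants of the $2\times2$ blocks fiber $M^H$ over $U(1)^{4g}$. The map $\Phi(x)\Phi(y)^{-1}$ on $SU(2)^{4g}$ has $1$ as its only critical value. So the fiber is homotopy equivalent to the complement in $SU(2)^{4g}$ of a submanifold of codimension three, and is simply connected. Both fixed Lagrangians are copies of $U(2)^{2g}$, and their fundamental groups are complementary summands of $\pi_1M^H=\ZZ^{4g}$.

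The group $H$ makes the normal bundle of $M^H$ a complex bundle, and the two Lagrangians give complex subbundles along the sides of $v$. Let $\nu(v)$ be their Maslov index, counted over $\CC$.

\begin{theorem}[Bai {\cite[Theorems 1.1 and 1.2]{Bai}}]\label{bai}
Let $L'=\phi_{k,0}D$ and let $h$ be small and nondegenerate. For each reducible orbit in $L_h\cap L'$ choose a point $p\in M^H$, a capping $v_p$, and a nearby capping $\hat v_p$ of a nearby point of $L\cap L'$. Then $\la_{SU(3)}(X_k)$ equals
\begin{equation}\label{count}
\sum_{p\ \rm irreducible}\ep(p)+\sum_{p\ \rm reducible}\ep(p)\bigl(\nu(v_p)-\kappa\,\omega(\hat v_p)\bigr).
\end{equation}
Here the sums are over orbits. The sign $\ep(p)$ is given by the parity of the Maslov index, taken in $M^H$ when $p$ is reducible. The constant $\kappa$ is universal, and adding a sphere to a capping does not change $\nu-\kappa\omega$. The identification with (\ref{def}) is term by term.
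\end{theorem}

We have absorbed the summand $1$ of (\ref{def}) into $\nu$. The expression (\ref{count}) makes sense for every $L'=\phi_{k,f}D$. The area of a capping is constant along arcs in $L^H\cap L'^H$, so the choice of $\hat v_p$ does not matter. We use only the following properties of the signs and indices.

(a) The parity of the Maslov index compares the intersection signs at $p$ and at $\theta$. The Lagrangians $L$ and $D$ are oriented as powers of $G$, and the sign at $\theta$ is a universal sign times $\det(V-V^T)^8=1$. So for irreducible $p$, up to a universal sign, $\ep(p)$ is the oriented intersection number in the irreducible part $\cR$ of $M_0/G$.

(b) The sum of the signs $\ep(p)$ near a component $c$ of the reducible part of $(L\cap L')/G$ is Casson's local intersection number in the $SU(2)$ character variety of $\Sigma$. We denote it by $\chi(c)$. By homotopy invariance, $\sum_c\chi(c)=2\la_{SU(2)}(X_k)$ for every $f$.

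(c) Let $p\neq\theta$ lie in $L\cap L'$. Take an equivariant Weinstein neighborhood of $L'$ whose fibers are transverse to $L$ at $p$. Near the orbit of $p$, each $L_h$ is the graph of the differential of an invariant function on $L'$. Let $\psi$ be the restriction of this function to a slice $S$ at $p$. We call this a \emph{chart}. Orbits of intersection are critical orbits of $\psi$, and differences of Maslov indices are differences of Morse indices. If $p$ is reducible, then $S=S_0\oplus S_1$, where the circle $H/\ZZ_3$ acts trivially on $S_0$ and by scalars on $S_1$. For a critical point in $S_0$, let $\ind_0$ be its index along $S_0$ and $\ind_1$ its complex index along $S_1$. Up to a common sign, the irreducible and reducible terms of (\ref{count}) in the chart are
\begin{equation}\label{chart}
(-1)^{\ind}\qquad\text{and}\qquad-(-1)^{\ind_0}(\ind_1+a).
\end{equation}
The common sign and the constant $a$ depend only on the chart. The relative sign is that of Remark \ref{sign}.

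\section{Deforming the Dehn twist}

\subsection{Independence of the perturbation}

\begin{proposition}\label{indep}
For $L'=\phi_{k,f}D$, the number (\ref{count}) is the same for all sufficiently small nondegenerate $h$.
\end{proposition}

\begin{proof}
Cover the nontrivial part of $L\cap L'$ by finitely many charts. Using an invariant partition of unity on $L$, we pass from one small $h$ to another in finitely many steps. Each step is supported either in one chart or in a set where it has no effect on the intersection. After adding the same tiny function at every stage, we may assume that all stages are nondegenerate. So it suffices to show that the sum of the terms (\ref{chart}) is unchanged by a compactly supported change of $\psi$. In an irreducible chart this is the Poincar\'e--Hopf theorem. In a reducible chart the same theorem on $S_0$ shows that $\sum(-1)^{\ind_0}$ is unchanged.

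For the remaining terms we use the real blow-up, as in \cite{KM}. Map $S_0\times\RR\times\mathbb P(S_1)$ to $S/H$ by $(s,r,[z])\mapsto(s,rz)$, where $|z|=1$. The field $\nabla\psi$ lifts to a smooth vector field. Each free critical orbit gives two zeros of index $(-1)^{\ind}$. The zeros with $r=0$ are the projectivized eigenspaces of the $S_1$--Hessians at the critical points in $S_0$. On the eigenspace with eigenvalue $e$, the linearization in the $r$ direction is $e$, and the normal linearization in $\mathbb P(S_1)$ is complex linear. So this eigenspace contributes $(-1)^{\ind_0}\operatorname{sign}(e)$ times its complex dimension. The total index is
$$2\sum(-1)^{\ind}+\sum(-1)^{\ind_0}(\dim_\CC S_1-2\ind_1).$$
It is unchanged by compactly supported changes, which proves the proposition.
\end{proof}

Denote this number by $\La(k,f)$. Then $\La(k,0)=\la_{SU(3)}(X_k)$.

\subsection{The character curve as a cycle}\label{cycle}
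Let $P$ be the set of $y\in SU(2)^{2g}$ with $\Phi(y)=e^{2\pi in}$ for some $0<n<1$, modulo the diagonal circle. The map $\Phi$ is a submersion where $\Phi\ne1$, so $P$ is an orientable manifold of dimension $6g-3$. Define
$$j(m,y)=(e^{-2\pi im}\cdot y,\,y).$$
This maps $\RR/\ZZ\times P$ to the irreducible $SU(2)$ character variety of $\Sigma$, in which $L$ defines a closed submanifold of codimension $6g-3$. The preimage $\cX$ of this submanifold consists of the $SU(2)$ representations of $\pi_1Z$ with $\mu\mapsto e^{2\pi im}$ and $\la\mapsto e^{2\pi in}\neq1$, modulo the diagonal circle. Pulling back the Thom class gives a class $[\cX]$ in the first Borel--Moore homology of $\cX$.

The map $r=(m,n)\colon\cX\to\RR/\ZZ\times(0,1)$ is proper. Its image $\Ga$ is a real algebraic image of dimension at most one \cite{CCGLS}. We set $C=r_*[\cX]$. This is a finite integer combination of oriented analytic arcs of finite length, with no boundary in $0<n<1$.

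\begin{lemma}\label{cyc}
The class $[\cX]$ can be oriented so that the following hold for all $(k,f)$, where $u=m+kn+f'(n)$.
\begin{enumerate}
\item[(i)] Let $c$ be a reducible component of $(L\cap\phi_{k,f}D)/G$ on which $\ell\ne1$. Then $2\chi(c)$ is the local intersection number, over $c$, of $[\cX]$ with the hypersurface $\{u\in\ZZ\}$ cooriented by $du$.
\item[(ii)] The map $(m,n)\mapsto(m+\frac12,n)$ preserves $C$, the map $(m,n)\mapsto(-m,1-n)$ takes $C$ to $-C$, and $\int_Cdn=4c_2$.
\item[(iii)] Suppose $\Ga\cap\{u\in\ZZ\}$ is finite. If $\varphi$ is smooth on $[0,1]$, with $\varphi(n)=\varphi(1-n)$ and $\varphi(0)=0$, then
$$\sum_c\chi(c)\varphi(n(c))=\tfrac12\int_C\bigl(\varphi\,du+B_1(u)\,d\varphi\bigr).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The hypersurface is a copy of $P$, and $j$ maps it onto the part of the $SU(2)$ locus of $\phi_{k,f}D$ where $\ell\ne1$. This map is induced from the Weyl map $SU(2)/U(1)\times(U(1)-1)\to SU(2)-1$ by pulling back along $\Phi$. So it is proper of degree two, and (i) is the projection formula. The choice of orientation is the same for all $(k,f)$, because all twists have the same derivative at $\theta$.

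The map $j$ is invariant under translation of $m$ by $\frac12$, which preserves orientation. It is also invariant under the Weyl involution, which preserves the orientation of $P$ and reverses that of $\RR/\ZZ$. This gives the two symmetries. Next choose $f$ equal to $-\frac12|\log\ell|^2$ near $1$. Then $\phi_{1,f}$ is the identity where $\ell$ is near $1$, and $n+f'(n)$ equals $0$ near $n=0$ and $1$ near $n=1$. The difference of the curves $\{m+n+f'(n)\in\ZZ\}$ and $\{m\in\ZZ\}$ is a compact cycle dual to $d(n+f'(n))$. By (b) and the projection formula,
$$2c_2=2\la_{SU(2)}(X_1)-2\la_{SU(2)}(X)=\tfrac12\int_Cd(n+f'(n))=\tfrac12\int_Cdn .$$

Finally, $dB_1(u)=du$ except for a jump of $-1$ at each integer. So on an arc $a$ whose interior meets $\{u\in\ZZ\}$ at finitely many points $q$, with local intersection numbers $i_q$,
\begin{equation}\label{stokes}
\sum_qi_q\,\varphi(q)=\int_a\bigl(\varphi\,du+B_1(u)\,d\varphi\bigr)-\bigl[\varphi B_1(u)\bigr]_{\partial a}.
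\end{equation}
For the cycle $C$ the boundary terms cancel or vanish. Intersections at vertices of $C$ are handled by adding a small constant to $u$ and passing to the limit. Under the hypothesis of (iii), $\pm n$ is constant on each $c$, and the components with $\ell=1$ contribute nothing. So (iii) follows from (i).
\end{proof}

Every nonhorizontal arc of $\Ga$ is crossed by the lines $m+kn\in\ZZ$ for large $k$. By (i), its multiplicity in $C$ is a local contribution to Casson's invariant. So integrals over $C$ against $dn$ do not depend on $F$.

\subsection{The variation formula}
Define
$$\cE(k,f)=\tfrac12\int_CB_2\bigl(m+kn+f'(n)\bigr)dn+\int_Cf(n)\,dm+4c_2\int_0^1\bigl(kf-\tfrac12f'^2\bigr)dn .$$

\begin{proposition}\label{vary}
There is a universal constant $\kappa_1$ such that $\La(k,f)-\kappa_1\cE(k,f)$ is independent of $f$.
\end{proposition}

\begin{proof}
By adding a large multiple of $3-\operatorname{Re}\tr$, we can write any test function as a difference of two whose derivatives in $n$ vanish only on $\frac12\ZZ$. So it suffices to consider a path $f_t=f+t\varphi$, $0\le t\le1$, with $\varphi$ of this kind. Write $\phi_t,u_t,\La(t),\cE(t)$ for the corresponding objects. A point of $\Ga$ with $n\ne\frac12$ satisfies $u_t\in\ZZ$ for only finitely many $t$. By definability, $\Ga\cap\{u_t\in\ZZ\}$ is therefore finite for all but finitely many $t$.

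Fix $t_0$ and let $t$ be close to $t_0$. Let $h$ be very small and nondegenerate for $\phi_tD$. The pair $(L_h,\phi_tD)$ computes $\La(t)$. By Proposition \ref{indep}, its image under $\phi_{t_0}\phi_t^{-1}$ computes $\La(t_0)$. The signs and Maslov indices in the two sums agree, and only the areas differ. Hence
$$\La(t)-\La(t_0)=-\kappa\sum_c\chi(c)\bigl(\omega(v_c)-\omega(\hat v_c)\bigr).$$
Here $c$ runs over the reducible components at time $t$, $v_c$ caps a point of $c$, and $\hat v_c$ is a nearby capping at time $t_0$.

On a short open interval on either side of $t_0$, the reducible intersection sets form a trivial definable family. So its components $c(t)$ have constant $\chi$. They have $C^1$ sections $p_c(t)$ that converge as $t\to t_0$, and the areas of their cappings converge as well. Since $\phi_tD$ moves by the Hamiltonian $\varphi\circ\ell$, which vanishes at $\theta$, the area of the capping of $p_c(t)$ has derivative $\pm\varphi(\ell(p_c(t)))$, with a universal sign. It follows that $\La(t)$ is continuous and piecewise $C^1$. By Lemma \ref{cyc}(iii), for all but finitely many $t$,
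$$\La'(t)=2\kappa_1\sum_c\chi(c)\varphi(n(c))=\kappa_1\int_C\bigl(\varphi\,du_t+B_1(u_t)\,d\varphi\bigr),$$
where $2\kappa_1=\pm\kappa$.

On the other hand, $\cE(t)$ is Lipschitz, and $B_2'=2B_1$. For the same values of $t$, the derivative of the first term of $\cE$ is $\int_CB_1(u_t)d\varphi$. The derivative of the other two is
$$\int_C\varphi\,dm+4c_2\int_0^1\varphi\,(k+f_t'')\,dn=\int_C\varphi\,du_t .$$
Thus $\La'=\kappa_1\cE'$.
\end{proof}

\section{The second difference}

\subsection{Two twists with disjoint supports away from a central element}
The conjugacy classes of $G$ form a triangle whose vertices are the central elements $z_0=1$, $z_1$ and $z_2=\zeta$. Let $t_0,t_1,t_2$ be barycentric coordinates. On $\{t_i>0\}$ there is an analytic equivariant logarithm $\xi_i$ with $\ell=z_i\exp\xi_i(\ell)$, and $\xi_i$ is the gradient of $\frac12|\xi_i|^2$.

Fix a closed ball $\Omega$ about $\zeta$ in which no matrix has the eigenvalue $1$. Choose $\eta>0$ so small that the sets $O_i=\{t_i>\eta\}$, $i=0,1$, cover the closure of $G-\Omega$. The subgroup $SU(2)$ corresponds to the median through $z_0$. So $O_0$ and $O_1$ meet $SU(2)$ in balls about $1$ and $-1$, and these balls cover $SU(2)$.

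Choose test functions $f_i$ equal to $-\frac12|\xi_i|^2$ on $O_i$, and put $\sigma_i=\phi_{1,f_i}$. On $O_i$ we have $T_{1,f_i}=z_i$. Hence
\begin{equation}\label{trivial}
\sigma_i\text{ is the identity on }\ell^{-1}(O_i).
\end{equation}
Fix $k$. For $I\subset\{0,1\}$, let $\phi_I=\phi_{k,0}\prod_{i\in I}\sigma_i$, and let $T_I$ be the corresponding map $G\to G$. For a function $\Psi(k,f)$, put
$$\delta\Psi=\sum_I(-1)^{|I|}\,\Psi\Bigl(k+|I|,\sum_{i\in I}f_i\Bigr).$$

\begin{lemma}\label{dE}
$\delta\cE$ is a universal multiple of $c_2$.
\end{lemma}

\begin{proof}
Divide $(0,1)$ into three intervals, on each of which $e^{2\pi in}$ stays in one $O_i$. On such an interval $n+f_i'(n)$ is a constant in $\frac12\ZZ$, by (\ref{trivial}). Since $C$ is invariant under translation of $m$ by $\frac12$, the Bernoulli integrals over this interval cancel in pairs. The second term of $\cE$ is linear in $f$, so it cancels too. The third contributes $4c_2\int_0^1(f_0+f_1-f_0'f_1')\,dn$.
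\end{proof}

Now fix a small $h$ that is nondegenerate for all four Lagrangians $\phi_ID$. Then $\delta\La$ is the sum of a reducible part and an irreducible part.

\subsection{The reducible part}

\begin{lemma}\label{dred}
The reducible part of $\delta\La$ is a universal multiple of $c_2$.
\end{lemma}

\begin{proof}
Let $Y_i$ be the set of points of $M_0\cap M^H$ with $\ell\in O_i$. Take a path $\gamma$ in $M^H$ from $\theta$ to $Y_i$, and an $H$--invariant Lagrangian subbundle of the normal bundle along $\gamma$. The map $\sigma_i$ fixes both ends of $\gamma$, and its derivative there is the identity. So $\gamma$ and $\sigma_i\gamma$ form a loop, and the subbundle and its image form a loop of Lagrangians. The loop bounds a disc $v$ in $M^H$, because $\sigma_i$ preserves determinants. Let $e_i$ be the Maslov index of the loop of Lagrangians over $v$, minus $\kappa\,\omega(v)$.

The number $e_i$ does not depend on $v$, by Theorem \ref{bai}, or on the subbundle, since any two are homotopic. It is unchanged when $\gamma$ is deformed with its end in $Y_i$, since $\sigma_i$ is symplectic. The fibers of $\Phi$ on $SU(2)^{2g}$ are connected \cite{AMM}, and $O_i\cap SU(2)$ is connected. So $Y_i$ fibers over $U(1)^{4g}$ with connected fiber, and $\pi_1Y_i\to\pi_1M^H$ is onto. Any two paths $\gamma$ are therefore homotopic. Thus $e_i$ is universal.

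Let $p$ be a reducible point of $L_h\cap\phi_ID$ with $i\notin I$ and with $\ell(p)$ in a fixed compact subset of $O_i$. By (\ref{trivial}), $p$ is also a point of $L_h\cap\sigma_i\phi_ID$, with the same sign, and conversely. We may use the same nearby point of $L$ for both. Gluing a disc $v$ as above to a capping for the first pair gives a capping for the second. So the weight $\nu-\kappa\omega$ of $p$ increases by exactly $e_i$.

Choose $n_0\in(0,\frac12)$ with $e^{2\pi in_0}\in O_0\cap O_1$. Divide the reducible points into those with $0\le n\le n_0$ and those with $n_0<n\le\frac12$. The first group pairs off under $\sigma_0$. It contributes $e_0$ times the change in its signed count when $\phi_{k,0}$ is replaced by $\sigma_1\phi_{k,0}$. This replacement does not affect the second group. So by (b) the change is $2\la_{SU(2)}(X_{k+1})-2\la_{SU(2)}(X_k)=2c_2$. In the same way the second group contributes $2e_1c_2$.
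\end{proof}

\subsection{The irreducible part}
Representations of $\pi_1F$ with $\Phi\in\Omega$ are irreducible, so $\Phi$ is a submersion over $\Omega$. Put $\widetilde\cM=\Phi^{-1}(\zeta)$ and $\cM=\widetilde\cM/\bar G$. The latter is the closed connected moduli space of stable bundles of rank three with a fixed determinant of degree prime to three. Let
$$E_0=\{(a\cdot y,\,y)\mid y\in\widetilde\cM,\ a\in\bar G\}/G\ \subset\ \cR .$$
This is a closed oriented submanifold of the middle dimension, which fibers over $\cM$ with fiber $\bar G$.

\begin{lemma}\label{dirr}
Up to a universal sign, the irreducible part of $\delta\La$ is $6\,L\cdot E_0$, where the intersection number is taken in $\cR$.
\end{lemma}

\begin{proof}
Enlarging $\Omega$ slightly, we may assume that no intersection point has $\ell\in\partial\Omega$. By (\ref{trivial}), the points with $\ell\notin\Omega$ cancel in pairs. Let $D_\Omega=\Phi^{-1}(\Omega)/G$ and
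$$E=\{(y,a)\in\Phi^{-1}(\Omega)\times\bar G\mid a\cdot\Phi(y)=\Phi(y)\}/G .$$
Map $E$ to $\cR$ by $(y,a)\mapsto(a\cdot y,y)$, and define $s_I\colon D_\Omega\to E$ by $s_I(y)=(y,T_I(\Phi y))$. Triangulate $D_\Omega$ so that each boundary simplex lies over $O_0$ or over $O_1$. Then $z=\sum_I(-1)^{|I|}s_{I*}[D_\Omega]$ is a cycle. By (a), the remaining points contribute the intersection number of its image with $L$.

Radial parallel transport with an invariant connection identifies $\Phi^{-1}(\Omega)$ equivariantly with $\widetilde\cM\times\Omega$. Contracting $\Omega$ radially then retracts $E$ onto $E_0$ by deformation. So $z$ is homologous to a multiple of $[E_0]$. The multiple can be computed in one fiber over $\cM$. It is the alternating count of the preimages in $\Omega$ of a generic point under the maps $T_I\colon G\to\bar G$. The preimages outside $\Omega$ cancel in pairs, so we may count over all of $G$. The map $T_I$ is homotopic to the power map with exponent $k+|I|$, whose degree as a map to $\bar G$ is $3(k+|I|)^2$. The alternating sum of these degrees is $6$.
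\end{proof}

For fibered knots the next result is Frohman's \cite{Fr}; see also \cite{BN}. We reduce the general case to his by working with the Atiyah--Bott classes, in the spirit of Donaldson's treatment of $SU(2)$ in \cite{Do}.

\begin{proposition}\label{frohman}
Up to a universal sign, $L\cdot E_0=2c_4+c_2^2$.
\end{proposition}

\begin{proof}
Use rational coefficients. Let $i_\pm\colon L\to R$ be the two projections, and put $N=i_+^{-1}(\widetilde\cM)/\bar G$. Both projections map $N$ to $\cM$. Pulling back the Thom class of $\widetilde\cM$ gives a fundamental class of $N$ in dimension $\dim\cM$, and hence a Gysin map $i_{+!}\colon H^*(N)\to H^*(\cM)$. The submanifold $\{\ell=\zeta\}/G$ of $\cR$ fibers over $\cM\times\cM$, and $E_0$ is the preimage of the diagonal. So, up to a universal sign, $L\cdot E_0$ is the coincidence number of $i_+$ and $i_-$. This is the supertrace of $i_{+!}i_-^*$ on $H^*(\cM)$.

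A point of $\cM$ is a flat $\bar G$--bundle on the closed surface $\hat F$ obtained by capping off $F$. Take the two generating characteristic classes of the universal bundle on $\cM\times\hat F$, and slant them with the homology of $\hat F$. The resulting classes generate the ring $H^*(\cM)$ \cite{AB}. A point of $N$ is a flat $\bar G$--bundle on $W$ with a 2--handle attached along $K$. This manifold is a connected cobordism between the two copies of $\hat F$. Hence $i_+^*$ and $i_-^*$ agree on the even generators, which come from $H_0(\hat F)$ and $H_2(\hat F)$.

The odd generators are restricted from
$$H^*_{\bar G}(R)=H^*(B\bar G)\otimes\textstyle\bigwedge^*(H_1F\oplus H_1F).$$
There is a similar description of $H^*_{\bar G}(L)$ with $H_1W$ in place of $H_1F$. In Alexander dual bases, $i_+^*$ and $i_-^*$ act on the exterior factor through $V$ and $V^T$. If $\alpha$ is a monomial in the even generators and $\beta$ is a monomial in the odd ones, then
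$$i_{+!}i_-^*(\alpha\beta)=\alpha\cdot(i_{+!}i_-^*\beta)|_{\cM}.$$
On the right, $i_{+!}$ is the equivariant Gysin map of $L\to R$. It is the adjoint of $i_+^*$ for the top degree pairings of the exterior algebras. Choosing a basis of $H^*(\cM)$ made of monomials, we see that the supertrace is a universal polynomial $p(V)$ on the affine space of matrices for which $V-V^T$ is the intersection form.

If $V$ is invertible, then $i_{+!}i_+^*=(\det V)^2$, and $A=V^{-1}V^T$ is symplectic. So $p(V)=(\det V)^2\,l(A)$. Here $l(A)$ is the polynomial in the entries of $A$ obtained by applying $A$ to the odd generators in our basis and taking the supertrace. If $A\in Sp(2g,\ZZ)$, then $l(A)$ is the Lefschetz number on $\cM$ of a mapping class inducing $A$. Put $\Delta(t)=t^{-g}\det(t-A)$. Frohman's equivariant form of the Atiyah--Bott recursion \cite{Fr} gives this Lefschetz number as the limit at $t=1$ of
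$$\frac{\Delta(t^3)\Delta(t^5)-(t+t^{-1})^2\Delta(t)\Delta(t^3)+(t^2+1+t^{-2})\Delta(t)^2}{(1-t^2)(1-t^4)^2(1-t^6)} .$$
Write $\Delta=\sum a_{2i}(t-2+t^{-1})^i$ and $t=e^s$. The denominator is $192s^4+O(s^5)$, and the numerator is $(384a_0a_4+192a_2^2)s^4+O(s^5)$. So $l(A)=2a_0a_4+a_2^2$. By Zariski density this holds for all symplectic $A$. For $A=V^{-1}V^T$, the polynomial $(\det V)\Delta$ is the Conway polynomial of $V$. Hence $p(V)=2c_4+c_2^2$ for invertible $V$. Both sides are polynomials in $V$, and invertible $V$ are dense in the affine space, so the equality holds for all $V$.
\end{proof}

\section{Dehn surgery formulas}

\subsection{The $SU(3)$ Casson invariant}
Put $E_k=\int_CB_2(m+kn)\,dn$.

\begin{theorem}\label{main}
For every knot $K$ in a homology sphere $X$ there is a real number $b(K)$ such that, for all $k\in\ZZ$,
$$\la_{SU(3)}(X_k)=\la_{SU(3)}(X)+\bigl(6c_4+3c_2^2+\tfrac23c_2\bigr)k^2+b(K)\,k+E_k-E_0 .$$
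Moreover $E_k=O(1/|k|)$.
\end{theorem}

\begin{proof}
By Proposition \ref{vary}, $\delta(\La-\kappa_1\cE)$ is the second difference of the sequence $\la_{SU(3)}(X_k)-\frac12\kappa_1E_k$. By Lemmas \ref{dE}--\ref{dirr} and Proposition \ref{frohman}, it equals $6\varepsilon(2c_4+c_2^2)+2\beta c_2$ for universal constants $\varepsilon=\pm1$ and $\beta$. So the sequence is a quadratic polynomial with leading coefficient $\varepsilon(6c_4+3c_2^2)+\beta c_2$. The estimate for $E_k$ holds because $k\,dn=du-dm$ for $u=m+kn$, and $B_2$ is bounded and has a bounded primitive.

It remains to find the constants. The torus knots $K(2,3)$ and $K(2,5)$ have Seifert surfaces of every genus $g\ge2$ with handlebody complement, so we may use them for every $g$. For the right hand trefoil, $\Ga$ is the image of the segment from $(\frac5{12},-2)$ to $(\frac1{12},0)$ together with its reflection through the origin \cite[Proposition 6.8]{BHKK}. For $k>0$, all flat connections on $X_k$ are regular, and the nontrivial $SU(2)$ connections have $\ep=+1$ \cite[Corollary 6.6 and Theorem 6.7]{BHKK}. So both segments have multiplicity one in the direction of increasing $n$. With $B_3(u)=u(u-\frac12)(u-1)$, this gives
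$$E_k=2\cdot\frac6{6k-1}\cdot\frac{B_3(\frac1{12})-B_3(\frac5{12})}3=\frac5{108(6k-1)} .$$
By \cite[Table 3]{BHKK} and Remark \ref{sign},
$$\la_{SU(3)}(X_k)=3k^2-k+\frac{24k^3+84k^2-13k}{6(6k-1)}=\frac{11}3k^2+\frac{13}9k+\frac5{108}+\frac5{108(6k-1)} .$$
Here $c_2=1$ and $c_4=0$, so $\kappa_1=2$ and $3\varepsilon+\beta=\frac{11}3$. For $K(2,5)$ we have $c_2=3$ and $c_4=1$, and the same table gives the leading coefficient $33+2$. So $33\varepsilon+3\beta=35$. Hence $\varepsilon=1$ and $\beta=\frac23$.
\end{proof}

\subsection{The rho invariants}
Theorem 5.7 of \cite{BHKK} applies to representations that are joined to the trivial one through flat connections on $Z$. The following variant needs no such path. For $\alpha\in\cX$ put $h^1(\alpha)=\dim_\CC H^1(Z;\CC^2_\alpha)$. If $\alpha$ extends over $X_k$, this agrees with $h^1$ on $X_k$, because the solid torus and its boundary are acyclic.

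\begin{proposition}\label{rho}
For each $\alpha\in\cX$ there is a number $\varrho_Z(\alpha)$ such that
$$\varrho_{X_k}(\alpha)=\varrho_Z(\alpha)+4kn(1-n)$$
whenever $m+kn\in\ZZ$. Along a piecewise smooth arc in $\cX$ on which $h^1$ is constant, these numbers can be chosen so that $d\varrho_Z=4(1-2n)\,dm$.
\end{proposition}

\begin{proof}
We use the terminology of \cite[Section 5]{BHKK}. Lift $m$ to $\RR$, and choose a flat connection $A$ on $Z$ in normal form, with holonomy $\alpha$ and boundary value $(m,n)$. Join the trivial connection to $A$ by a path of connections in normal form. At first the path is flat and abelian, and its boundary value moves a short distance along the $m$--axis. After that it need not be flat, and its boundary value stays in the strip $0<n<1$.

Let $s$ be the spectral flow on $Z$ with $P^-$ boundary conditions along the second part of the path. Let $t$ be the integral over $Z$ of the Chern--Simons form of $A$. The boundary is acyclic along the second part, and the kernels at its ends are cohomology groups. So $s$ does not depend on the metric, and neither $s$ nor $t$ involves $k$.

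In the coordinates of the filling torus the boundary value is $(m+kn,n)$. Hence the three integers of \cite[Subsection 5.1]{BHKK} are $a=m+kn$ and $b=c=0$. Theorem 5.4 of \cite{BHKK}, which allows paths that are not flat, gives $SF_{\CC^2}=s+2a-2$. The computation on the solid torus in the proof of Theorem 5.5 there gives $cs=t+an$. Substituting in $\varrho=2SF_{\CC^2}-4cs+2-h^1$ proves the formula, with
$$\varrho_Z=2s-4t+4m(1-n)-2-h^1 .$$
Along an arc of flat connections with $h^1$ constant, $s$ is constant, and $dt=n\,dm-m\,dn$ by \cite[Lemma 5.6]{BHKK}. This gives the second statement.
\end{proof}

\subsection{The integer valued invariant}
Choose a finite set $\Ga_0\subset\Ga$ containing the points with $n=\frac12$ and $2m\in\ZZ$, with the following property. The set $\Ga-\Ga_0$ is a disjoint union of open analytic arcs, and over each arc $r\colon\cX\to\Ga$ is definably trivial, compatibly with the function $h^1$.

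\begin{theorem}\label{tauthm}
For every knot $K$ in a homology sphere $X$ there is a real number $b'(K)$ such that
$$\tau_{SU(3)}(X_k)=(6c_4+3c_2^2)k^2+b'(K)\,k+O(1).$$
If $X=S^3$, there are constants $J$ and $J_q$, for $q=(m_q,n_q)\in\Ga_0$, such that the bounded term equals
$$J+\sum_{q\in\Ga_0}J_q\,B_1(m_q+kn_q)$$
whenever the line $m+kn\in\ZZ$ meets $\Ga$ in a finite set disjoint from $\Ga_0$.
\end{theorem}

\begin{proof}
Put $u=m+kn$. For all but finitely many $k$, the line $u\in\ZZ$ meets $\Ga$ in a finite set. We consider only such $k$, and evaluate the sum in (\ref{taudef}).

Call the components of $r^{-1}(\Ga-\Ga_0)$ \emph{sheets}. Each sheet $s$ lies over an oriented arc $a_s$ and inherits a multiplicity $\chi_s$ from $[\cX]$, and $C=\sum\chi_sa_s$. Let $\varrho_s$ be the function on $a_s$ obtained by applying the second formula of (\ref{taudef}) to $\varrho_Z$ on the fibers of $s$. The rho invariant is constant on each component of a level set of $h^1$ in a fiber. So we can compute $\varrho_s$ along one section through each of these finitely many components. Proposition \ref{rho} then gives $d\varrho_s=4(1-2n)\,dm$. In particular $\varrho_s$ is bounded.

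On the components with $\ell\ne1$ we have $\bar\varrho=\bar\varrho_Z+4kn(1-n)$. By Lemma \ref{cyc}(iii), the second summand contributes
$$k\int_C\bigl(n(1-n)\,du+(1-2n)B_1(u)\,dn\bigr)$$
to $\frac12\sum\chi(c)\bar\varrho(c)$. By Lemma \ref{cyc}(i) and (\ref{stokes}), the first summand, on the components that do not lie over $\Ga_0$, contributes
$$\tfrac14\sum_s\chi_s\int_{a_s}\varrho_s\,du+\int_C(1-2n)B_1(u)\,dm-\tfrac14\sum_s\chi_s\bigl[\varrho_sB_1(u)\bigr]_{\partial a_s}.$$
The boundary values are limits along the arcs. The two integrals containing $B_1$ add up to
$$\int_C(1-2n)B_1(u)\,du=\tfrac12\int_C(1-2n)\,dB_2(u)=E_k+\text{const},$$
because the boundary terms at $n=0$ and $n=1$ do not depend on $k$. The other two integrals add up to a quadratic polynomial in $k$, with leading coefficient $\int_Cn(1-n)\,dn=\frac23c_2$. Subtracting from Theorem \ref{main}, we obtain
\begin{equation}\label{tauexact}
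\tau_{SU(3)}(X_k)=(6c_4+3c_2^2)k^2+b'k+\text{const}+\tfrac14\sum_s\chi_s\bigl[\varrho_sB_1(u)\bigr]_{\partial a_s}-R_k .
\end{equation}
Here $R_k$ is the sum of the terms $\frac12\chi(c)\bar\varrho_Z(c)$ for the components over $\Ga_0$, and of the terms $\frac12\chi(c)\bar\varrho(c)$ for the components with $\ell=1$.

We show that $R_k$ is bounded. The components in question belong to a finite list that does not depend on $k$. Over $\Ga_0$, the numbers $\bar\varrho_Z(c)$ do not depend on $k$ either. If $\ell=1$, then $\alpha$ is trivial on the boundary torus. It extends over the cobordism from $X$ to $X_k$ obtained by attaching 2--handles along $K$ and along a meridian. The signature theorem \cite{APS} gives $|\varrho_{X_k}(\alpha)-\varrho_X(\alpha)|\le8$. Also $\varrho_X$ is bounded \cite[Proposition 1]{BHK1}, and $h^1$ is bounded in terms of $g$.

It remains to bound $\chi(c)$. Suppose $c$ lies over $(m_0,n_0)$, where $(m_0,n_0)=(0,0)$ if $\ell=1$. Near $c$, the $SU(2)$ twist conjugates by $e^{2\pi i(k(n-n_0)-m_0)}$. This makes sense for real $k$, and on the region $|k(n-n_0)|\le1$ it is a definable family. For large $|k|$, $c$ is open and closed in the intersection set. By definable triviality, it is isolated uniformly on compact intervals of large $|k|$. So $\chi(c)$ is eventually constant as $k\to\infty$ and as $k\to-\infty$. This proves the first statement.

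If $X=S^3$, then $\mu$ normally generates $\pi_1Z$, so there are no components with $\ell=1$. Under the hypothesis on $k$ we therefore have $R_k=0$. The trivial representation is not a limit of irreducible ones \cite{Kl}, so the ends of $\Ga$ at $n=0$ and $n=1$ have $m\notin\ZZ$. Their boundary terms in (\ref{tauexact}) are independent of $k$. The other boundary terms have the stated form.
\end{proof}

\section{Computations}

\subsection{Dehn surgeries on the figure eight knot}

\begin{theorem}\label{eight}
Let $X_k$ be $1/k$ surgery on the figure eight knot. Then
$$\la_{SU(3)}(X_k)=\tfrac73k^2-\int_0^1\sum_m\bigl(B_2(m+kn)-B_2(m)\bigr)\,dn ,$$
where the sum is over the four $m\in\RR/\ZZ$ with $4\cos4\pi m=1-\sqrt{17+8\cos2\pi n}$. Also
$$\tau_{SU(3)}(X_k)=\begin{cases}3k^2&\text{if $k$ is even,}\\3k^2+1&\text{if $k$ is odd.}\end{cases}$$
\end{theorem}

\begin{proof}
Here $c_2=-1$ and $c_4=0$. The irreducible $SU(2)$ character variety is a circle \cite{Kl}. By the formula for the $A$--polynomial \cite{CCGLS}, $r$ identifies $\cX$ with the set
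$$\cos2\pi n=\cos8\pi m-\cos4\pi m-1,\qquad m\in\pm[\tfrac16,\tfrac13],\quad 0<n<1 .$$
This consists of the four disjoint arcs in the statement, none of which is straight. The two symmetries of Lemma \ref{cyc}(ii) permute them transitively, and $\int_Cdn=-4$. So each has multiplicity $-1$ in the direction of increasing $n$. The knot is amphichiral, so $X_{-k}\cong-X_k$. Since $E_k$ is bounded, Theorem \ref{main} forces $b(K)=0$. This proves the first formula. For the same reason $b'(K)=0$.

The torsion of $Z$ with coefficients in $\CC^2_\alpha$ is $2-2\tr\alpha(\mu)$, and $h^1(\alpha)\ne0$ exactly where this expression vanishes \cite{Ki}. So we may take $\Ga_0=\{(\pm\frac16,\frac12)\}$. No line $m+kn\in\ZZ$ meets $\Ga_0$. By Theorem \ref{tauthm}, $\tau_{SU(3)}(X_k)-3k^2$ depends only on the parity of $k$. Finally $X_0=S^3$ and $X_1\cong\pm\Sigma(2,3,7)$, and $\tau_{SU(3)}(\Sigma(2,3,7))=4$ \cite{BHK1}.
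\end{proof}

\begin{remark}
The case $k=1$ tests the whole formula, including Remark \ref{sign}. By \cite{BHKK}, $\la_{SU(3)}(\Sigma(2,3,7))=4-\frac{73}{42}=\frac73-\frac1{14}$. So the integral in Theorem \ref{eight} must equal $\frac1{14}$ when $k=1$. Numerical integration gives $0.0714$.
\end{remark}

\subsection{Dehn surgeries on torus knots}

\begin{corollary}
For every $(p,q)$ torus knot,
$$\la_{SU(3)}(X_k)=\bigl(6c_4+3c_2^2+\tfrac23c_2\bigr)k^2+b(K)\,k-\frac{pqk}{pqk-1}\,E_0 .$$
\end{corollary}

\begin{proof}
The set $\Ga$ lies in the lines $pqm+n\in\frac12\ZZ$ \cite[Section 6]{BHKK}. So $C$ is a combination of parallel segments running from $n=0$ to $n=1$. On them $du=(k-\frac1{pq})\,dn$, and the values of $u$ modulo $\ZZ$ at their ends do not depend on $k$. Hence $E_k=E_0/(1-pqk)$.
\end{proof}

Thus the rational functions found in \cite{BHKK} occur for all torus knots, and their leading coefficients are given by the Alexander polynomial. The rows for $K(2,7)$ and $K(2,9)$ in \cite[Table 3]{BHKK} were not used above. They have leading coefficients $138+4$ and $390+\frac{20}3$, in agreement with the corollary.

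\subsection{Concluding remarks and open problems}
The linear coefficients $b(K)$ and $b'(K)$ remain to be understood. They are not both polynomials in the Conway coefficients. For instance $b(K)$ changes sign under mirror image, and it equals $\frac{13}9$ for the right hand trefoil. It would be useful to have a formula for them in terms of 0--surgery, or a crossing change formula.

Bai and Zhang \cite{BZ} have defined $SU(N)$ Casson invariants, and Bai \cite{Bai} expects them to grow like $k^{N-1}$. The conjugacy classes of $SU(N)$ form a simplex with $N$ central vertices, so there are analogues $\sigma_0,\dots,\sigma_{N-2}$ of the twists of Section 4. We have not analyzed the reducible strata for $N>3$, and that case remains open.

\begin{thebibliography}{99}
\bibitem{AM} S Akbulut, J McCarthy, \emph{Casson's invariant for oriented homology 3--spheres}, Princeton University Press (1990)
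\bibitem{AMM} A Alekseev, A Malkin, E Meinrenken, \emph{Lie group valued moment maps}, J. Differential Geom. 48 (1998)
\bibitem{AB} M\,F Atiyah, R Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London Ser. A 308 (1983)
\bibitem{APS} M\,F Atiyah, V\,K Patodi, I\,M Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. 78 (1975)
\bibitem{Bai} S Bai, \emph{A symplectic formula of generalized Casson invariants}, arXiv:2102.03665
\bibitem{BZ} S Bai, B Zhang, \emph{Equivariant Cerf theory and perturbative $SU(n)$ Casson invariants}, preprint (2020)
\bibitem{BH} H\,U Boden, C\,M Herald, \emph{The $SU(3)$ Casson invariant for integral homology 3--spheres}, J. Differential Geom. 50 (1998) 147--206, arXiv:math/9809124
\bibitem{BHK1} H\,U Boden, C\,M Herald, P\,A Kirk, \emph{An integer valued $SU(3)$ Casson invariant}, Math. Res. Lett. 8 (2001) 589--603, arXiv:math/0008085
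\bibitem{BHK2} H\,U Boden, C\,M Herald, P\,A Kirk, \emph{The integer valued $SU(3)$ Casson invariant for Brieskorn spheres}, J. Differential Geom. 71 (2005) 23--83
\bibitem{BHKK} H\,U Boden, C\,M Herald, P\,A Kirk, E\,P Klassen, \emph{Gauge theoretic invariants of Dehn surgeries on knots}, Geom. Topol. 5 (2001) 143--226
\bibitem{BHi} H\,U Boden, B Himpel, \emph{Splitting the spectral flow and the $SU(3)$ Casson invariant for spliced sums}, Algebr. Geom. Topol. 9 (2009)
\bibitem{BN} H\,U Boden, A Nicas, \emph{Universal formulae for $SU(n)$ Casson invariants of knots}, Trans. Amer. Math. Soc. 352 (2000)
\bibitem{CLM} S\,E Cappell, R Lee, E\,Y Miller, \emph{A perturbative $SU(3)$ Casson invariant}, Comment. Math. Helv. 77 (2002) 491--523
\bibitem{CCGLS} D Cooper, M Culler, H Gillet, D\,D Long, P\,B Shalen, \emph{Plane curves associated to character varieties of 3--manifolds}, Invent. Math. 118 (1994)
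\bibitem{Do} S\,K Donaldson, \emph{Topological field theories and formulae of Casson and Meng--Taubes}, Geom. Topol. Monogr. 2 (1999)
\bibitem{DM} L van den Dries, C Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. 84 (1996)
\bibitem{Fr} C Frohman, \emph{Unitary representations of knot groups}, Topology 32 (1993)
\bibitem{Go} W\,M Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986)
\bibitem{Je} L\,C Jeffrey, \emph{Extended moduli spaces of flat connections on Riemann surfaces}, Math. Ann. 298 (1994)
\bibitem{Ki} T Kitano, \emph{Reidemeister torsion of the figure-eight knot exterior for $SL(2;\CC)$--representations}, Osaka J. Math. 31 (1994)
\bibitem{Kl} E\,P Klassen, \emph{Representations of knot groups in $SU(2)$}, Trans. Amer. Math. Soc. 326 (1991)
\bibitem{KM} P Kronheimer, T Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press (2007)
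\bibitem{Ta} C\,H Taubes, \emph{Casson's invariant and gauge theory}, J. Differential Geom. 31 (1990)
\bibitem{Wa} A\,G Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969)
\end{thebibliography}

\end{document}
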